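# On the homotopy type of local Shimura varieties.

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Berkovich spaces underlying local Shimura varieties over $\mathbb C_p$, at arbitrary level. For a Hodge–Newton irreducible datum $(G,b,\mu)$ with $G$ quasi-split, we prove that every connected component has the rational homology of a point. For $\mathrm{GL}_n$ and $\mathrm{GSp}_{2g}$ we prove that every connected component is contractible. The main tool is a homotopy obtained by moving the leg of a $p$-adic shtuka.

## Introduction.

Local Shimura varieties were predicted by Rapoport and Viehmann [RV14] and constructed by Scholze and Weinstein [SW20]. They are the $p$-adic counterparts of Hermitian symmetric domains. The basic topological fact about a Hermitian symmetric domain is that it is contractible. In this article we investigate the corresponding $p$-adic statement.

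Let $(G,b,\mu)$ be a local Shimura datum over $\mathbb Q_p$. For a compact open subgroup $K\subseteq G(\mathbb Q_p)$, let $\mathrm{Sht}_K$ be the local Shimura variety of level $K$ over $\mathbb C_p$, and let $[\mathrm{Sht}_K]$ be the topological space underlying its Berkovich space. Gleason [Gle21] computed $\pi_0([\mathrm{Sht}_K])$ when $G$ is unramified and $(b,\mu)$ is HN-irreducible (Hodge–Newton irreducible). If $G^{\rm der}$ is simply connected, this set is a torsor under $G^{\rm ab}(\mathbb Q_p)/\det K$. Our first result determines the rational homology in all degrees.

**Theorem 1** (Theorem 3.5). *Suppose that $G$ is quasi-split and that $(b,\mu)$ is HN-irreducible. Then, for every $K$,*
$$H_i([\mathrm{Sht}_K],\mathbb Q)=0\qquad\text{for all } i>0 .$$
*The same holds with coefficients in $\mathbb F_\ell$, for every prime $\ell$ that does not divide the pro-order of any compact subgroup of $G^{\rm sc}(\mathbb Q_p)$.*

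For the linear and symplectic Rapoport–Zink towers we determine the homotopy type itself.

**Theorem 2** (Theorem 4.6). *Suppose that $G$ is $\mathrm{GL}_n$ or $\mathrm{GSp}_{2g}$ and that $(b,\mu)$ is HN-irreducible. Then, for every $K$, every connected component of $[\mathrm{Sht}_K]$ is contractible.*

Theorem 2 covers the tower attached to any $p$-divisible group over $\bar{\mathbb F}_p$ without étale or multiplicative part, with or without a principal polarization. There is no restriction on $p$, the height, the dimension or the level.

**Remark 1.** By [Ber99], Theorem 2 implies that the dual complex of any strictly semistable formal model of a component is contractible. By $p$-adic uniformization [RZ96, Chapter 6], it also implies that the components of the tube over the supersingular locus of a Siegel modular variety are aspherical. Here the level away from $p$ is sufficiently small and the level at $p$ is arbitrary.

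**Remark 2.** We expect contractibility in the generality of Theorem 1, but we do not prove it. The only missing step is Proposition 4.4. We do not treat non-quasi-split groups or non-minuscule $\mu$.

Let us discuss earlier work. Connected components were determined in increasing generality by de Jong [dJ95], Strauch [Str08], Chen [Che14], Gleason [Gle21], and Gleason–Lim–Xu [GLX26] together with Gleason–Lourenço [GL22]. Much less is known beyond $\pi_0$. Drinfeld's symmetric space retracts onto a Bruhat–Tits building [Ber95]. Fargues [Far07] relates the Lubin–Tate tower to the building, and Shen–Zhao [SZ25] relate period domains to buildings. At deep level, the closest result we know is Weinstein's [Wei16]. For odd $p$ he constructs semistable models of the Lubin–Tate tower of height two, using non-abelian Lubin–Tate theory, and the components of the resulting dual graph are trees. Our proofs use no integral models, affine Deligne–Lusztig varieties or automorphic input. In degree zero they give a new proof of the known connectedness theorem for quasi-split groups.

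Let us sketch the strategy. Assume that $G^{\rm der}$ is simply connected, and let $Z^1$ be a fiber of the determinant map at infinite level. The central statement is the following.

**Theorem 3** (Corollary 3.4). *Under the hypotheses of Theorem 1, let $A\subseteq[Z^1]$ be compact and let $g\in G^{\rm der}(\mathbb Q_p)$. Then the map $A\to[Z^1]$, $x\mapsto xg$, is homotopic to the inclusion.*

As in Berkovich's work [Ber90], our homotopies send a point to the Gauss points of growing polydiscs around it. They lift to pro-$p$ covers by a principle that goes back to Raynaud [Ray90]. The difficulty is to find large discs over which the tower is such a cover. We find them by letting the leg of the shtuka move, so our homotopies do not respect the structure map to $\operatorname{Spd}\mathbb C_p$.

More precisely, over the Lubin–Tate extension of the reflex field the leg is a point of a punctured disc $\mathbb D^*$. An open part of the moduli space is a torsor under a unipotent group $N(\mathbb Q_p)$ over a product $Y\times\mathbb D^*$, and this torsor extends across the puncture. Along growing discs its monodromy exhausts $N(\mathbb Q_p)$, which gives Theorem 3. The space $Y$ is a fiber of one of the charts of [FS21, §V.3], and the point of view is close to Weinstein's description of the Lubin–Tate tower at infinite level [Wei16].

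Theorem 1 follows by comparing $[Z^1]$ with the period domain. For Theorem 2 we contract $Y$ along a tower of Banach–Colmez spaces, and we descend to finite level by a version of Smith theory for $p$-adic Lie groups.

In §2 we construct lifts of Gauss points and prove that local monodromy groups are open. In §3 we move the leg and prove Theorems 3 and 1. In §4 we prove Theorem 2.

## 1. Notation.

Let $k=\bar{\mathbb F}_p$. The letter $C$ denotes an algebraically closed nonarchimedean field of residue characteristic $p$.

For an affinoid perfectoid space $S$, let $[S]$ be the maximal Hausdorff quotient of $|S|$, that is, its Berkovich spectrum [Sch17, §13]. For a small v-sheaf $X$ put $[X]=\varinjlim_{S\to X}[S]$. This is functorial for all maps of v-sheaves, whether or not they respect a base field. Points of $[X]$ are equivalence classes of maps $\operatorname{Spa}C\to X$. For a partially proper rigid space we recover the usual Berkovich space.

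A *test space* is a strictly totally disconnected perfectoid space $S$. Its residue fields are algebraically closed, and every closed subset of $[S]$ comes from a test space. Continuity of a map out of $[X]\times[0,1]$ can be checked on test spaces over $X$. We call a nonempty topological space *compactly contractible* if the inclusion of each compact subset is null-homotopic.

We write $X_{\rm FF}$ for the (relative) Fargues–Fontaine curve and $\mathcal{BC}(\mathcal V)$ for the v-sheaf of sections of a vector bundle $\mathcal V$. We freely use the following facts from [FS21, §§II.2–II.3]:

- the classification of bundles and the semicontinuity of slopes;
- the equivalence between semistable bundles of slope $0$ and $\mathbb Q_p$-local systems;
- the identity $R\Gamma(X_{{\rm FF},S},\mathcal O)=R\Gamma_{\text{proét}}(S,\mathbb Q_p)$;
- the connectedness of $\mathcal{BC}(\mathcal V)$ over $C$ when $\mathcal V$ has positive slopes.

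Throughout, $G$ is quasi-split, with a rational Borel pair $T\subseteq B$. We take $\mu\in X_*(T)$ dominant and minuscule, with reflex field $E$ and Galois average $\bar\mu$. Put $\mathcal E=\mathcal E_b$ and let $\nu$ be its dominant Harder–Narasimhan vector. The space $\mathrm{Sht}_{G,b,\mu,\infty}\to\mathrm{Div}^1_E$ classifies a leg $\infty$ and a section $\alpha$ of $\mathcal E$ away from $\infty$ such that, locally,
$$\alpha\in\mathcal E(B^+_{\rm dR})\,\mu(\xi)\,G(B^+_{\rm dR}).$$
We assume that this space is nonempty and that $(b,\mu)$ is *HN-irreducible*: $\bar\mu-\nu$ is a combination of all the simple coroots with strictly positive coefficients. Other sign conventions replace $(\mu,\nu)$ by $(-w_0\mu,-w_0\nu)$, which does not affect this condition.

Let $Z$ be the base change of $\mathrm{Sht}_{G,b,\mu,\infty}$ to $\mathbb C_p$, so that $\mathrm{Sht}_K=Z/K$. We use three results.

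1. $Z$ is a $G(\mathbb Q_p)$-torsor over a partially proper open subset $\mathcal F^a$ of the flag variety $\mathcal F$ of type $\mu$, and $Z/K\to\mathcal F^a$ is étale [SW20, Lectures 23–24].
2. For every local Shimura datum, HN-irreducible or not, $\mathcal F^a_C$ is dense in $\mathcal F_C$ for all $C\supseteq\mathbb C_p$ [GL22, Theorem 1.1].
3. $[Z/K]$ is locally contractible [Ber99, Theorem 9.1]. It is also locally compact, second countable and finite dimensional. Hence it is an absolute neighborhood retract, it has the homotopy type of a CW complex, and its sheaf and singular cohomology agree.

If $G^{\rm der}$ is simply connected, we put $\mathsf G=G^{\rm der}(\mathbb Q_p)$ and let $Z^1\subseteq Z$ be a fiber of the determinant map to the moduli space for $G^{\rm ab}$. By Kneser's theorem $Z^1\to\mathcal F^a$ is a $\mathsf G$-torsor. For general $G$ we form $Z^1$ using a z-extension, and then $Z=Z^1\times^{\mathsf G}G(\mathbb Q_p)$ by [PR24, §3.1] (see also [Gle21, §3.3]). So every $\mathrm{Sht}_K$ is a disjoint union of spaces $Z^1/K'$ with $K'\subseteq\mathsf G$ compact open. We therefore assume from now on that $G^{\rm der}$ is simply connected, and we study the quotients $[Z^1]/K'$. The space $[Z^1]$ is locally compact Hausdorff, and each of its compact subsets is the image of a test space.

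## 2. Gauss points and monodromy.

### 2.1. Pro-$p$ covers of polydiscs.

The following lemma is a local form of the principle in [Ray90]. The field $C$ may have either characteristic.

**Lemma 2.1.** *Let $\mathbb B$ be a closed polydisc over $C$ with Gauss point $\eta$. If $Q\to\mathbb B$ is a connected torsor under a pro-$p$ group, then $[Q]$ has exactly one point over $\eta$.*

*Proof.* We may assume that the group is finite and, after enlarging $C$, that $\mathbb B$ is the unit polydisc. A proper decomposition group at $\eta$ would lie in a normal subgroup of index $p$. So it suffices to show that a finite étale cover $Q\to\mathbb B$ of degree $n$ that splits completely over $\eta$ has a section.

Suppose first that $\mathcal O(\mathbb B)=C\langle z\rangle$, and let $R=\mathcal O(Q)$. The ring $R^\circ$ is finite over $O_C\langle z\rangle$ [BGR84, §6.4.1]. Its reduction $\tilde R$ is torsion free over $\tilde C[z]$ and generically isomorphic to $\tilde C(z)^n$. So $\tilde R$ is free of rank $n$, and by Nakayama's lemma so is $R^\circ$. The discriminant of $R^\circ$ is a unit in $C\langle z\rangle$ with nonzero reduction, hence a unit in $O_C\langle z\rangle$. Thus $\tilde R$ is étale and generically split, hence split. Lifting idempotents shows that $Q$ is split.

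In general, choose a point of $Q$ over the origin. Each $f\in\mathcal O(Q)$ has a Taylor expansion $\sum_jP_j(z)$ there, with $P_j$ homogeneous of degree $j$. Over an extension $C'\supseteq\mathcal H(\eta)$, consider the disc $t\mapsto t\cdot z(\eta)$, $|t|\le1$. Its Gauss point maps to $\eta$, so $Q$ splits over it. Hence $|P_j(\eta)|\to0$. The Taylor expansions therefore converge on $\mathbb B$ and define a section. ∎

Let $S=\operatorname{Spa}(R,R^+)$ be a test space over $C$, and let $\mathbb B_{S,\rho}$ be a relative closed polydisc of radius $\rho\in|C^\times|$. Let $H$ be an increasing union of open pro-$p$ subgroups, for example the $\mathbb Q_p$-points of a unipotent group. Let $Q\to\mathbb B_{S,\rho}$ be an $H$-torsor with a section $e$ over the center. By quasicompactness, $Q$ has a reduction to an open pro-$p$ subgroup, and we may choose the reduction to contain $e$.

For $s\in[S]$ and $0\le r\le\rho$, restrict $Q$ to the polydisc of radius $r$ over $s$, and take the connected component containing $e(s)$. Let $H_{s,r}\subseteq H$ be the stabilizer of this component. Let $e_r(s)\in[Q]$ be its unique point over the Gauss point. We call $e_r$ the *Gauss lift* of $e$. We have $e_0=e$, and $H_{s,r}$ fixes $e_r(s)$. Both constructions commute with base change in $S$.

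**Proposition 2.2.** *The following statements hold.*

1. *The map $(s,r)\mapsto e_r(s)$ is continuous.*
2. *Suppose that $H$ is a $p$-adic Lie group, that $H_{s,r}$ is open, and that $r<r'\le\rho$. Then $H_{s',r'}\supseteq H_{s,r}$ for all $s'$ near $s$.*

*Proof.* We may assume that $H$ is pro-$p$, so that $[Q]$ is compact.

For (1) we show that the graph is closed. Let $(s_i,r_i)\to(s,r)$ be a net with $e_{r_i}(s_i)\to x$. Gauss points vary continuously, so $x$ lies over the Gauss point of radius $r$ above $s$. The components defining the $e_{r_i}(s_i)$ are compact and connected. After passing to a subnet, they converge in the Vietoris topology to a compact connected subset of $[Q]$. This subset contains $e(s)$ and $x$, and it lies over the polydisc of radius $r$ above $s$. Thus $x=e_r(s)$.

For (2), choose $H'\subseteq H_{s,r}$ open and normal in $H$. Its Frattini subgroup $\Phi(H')$ is open. A closed subgroup that contains $H'$ modulo $\Phi(H')$ contains $H'$. So we may divide by $\Phi(H')$ and assume that $H$ is finite.

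If the claim fails, there is a subgroup $H_1\not\supseteq H_{s,r}$ with $H_{s',r'}=H_1$ for points $s'$ arbitrarily close to $s$. Let $f$ be a function on $Q/H_1$, with Taylor expansion $\sum a_Iz^I$ along $e$, where $a_I\in R$. At each such $s'$, the cover $Q/H_1$ has a section through $e$ over the polydisc of radius $r'$. Hence $|a_I(s')|\,r'^{|I|}\le\|f\|$. By continuity the same bound holds at $s$. So at $s$ all these expansions converge on the polydisc of radius $r$, and they define a section there. This gives $H_{s,r}\subseteq H_1$, a contradiction. ∎

**Corollary 2.3.** *Let $H$ be the $\mathbb Q_p$-points of a unipotent group. Let $Q$ be an $H$-torsor over the open polydisc of radius $\rho_\infty\le\infty$ over $S$. Let $o$ be a section over the origin, with groups $H_{s,r}$, and let $e$ be a section over another $S$-point. If $\bigcup_rH_{s,r}=H$ for every $s$, then $e_r=o_r$ on $[S]$ for $r$ close to $\rho_\infty$.*

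*Proof.* Take a closed polydisc containing both centers. Over it, reduce $Q$ to a compact open subgroup $H_1$ so that the reduction contains both sections. For all larger $r$ we have $e_r(s)\in o_r(s)H_1$. By Baire's theorem, for each $s$ some $H_{s,r}$ is open, and hence some $H_{s,r}$ contains $H_1$. By Proposition 2.2(2) and compactness, one $r$ works for all $s$. Then $H_1$ fixes $o_r(s)$. ∎

### 2.2. Monodromy on small polydiscs.

The next proposition is where HN-irreducibility enters. It is a geometric counterpart of Chen's theorem on generic crystalline representations [Che14].

**Proposition 2.4.** *Let $\mathbb B\to\mathcal F^a_C$ be a smooth map from a closed polydisc over $C\supseteq\mathbb C_p$. If the pullback of $Z^1$ reduces to a compact subgroup $H\subseteq\mathsf G$, then $H$ is open.*

*Proof.* It suffices to prove that $H$ is Zariski dense in $G^{\rm der}$. Indeed, $\operatorname{Lie}H$ is then an ideal with nonzero projection to every simple factor. By Chevalley's theorem, it suffices to rule out an $H$-stable line $\mathbb Q_pv$ in an irreducible representation $V$ of $G$ on which $G^{\rm der}$ acts nontrivially. Suppose there is such a line.

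We use the identity $H^0(\mathbb B,\mathbb B^+_{\rm dR})=B^+_{\rm dR}(C)$. To see it, recall that the obstruction to lifting $f\in\mathcal O(\mathbb B)$ modulo $\xi^2$ is $\pm df\in H^1(\mathbb B_{\text{proét}},\hat{\mathcal O}(1))=\Omega^1(\mathbb B)$ (compare [Sch13, §6]). So a section of $\mathbb B^+_{\rm dR}$ is constant modulo $\xi$. We subtract a constant, divide by $\xi$, and repeat.

Let $\tilde{\mathbb B}\to\mathbb B$ be the $H$-torsor. The completion of $\mathcal E$ at $\infty$ is canonically trivial. So $\alpha(v)$ is an element of $V\otimes\mathbb B_{\rm dR}(\tilde{\mathbb B})$, on which $H$ acts by a character. In a basis of $V$, write $\alpha(v)=\xi^a(y_1,\dots,y_n)$ with $y_j\in\mathbb B_{\rm dR}^+(\tilde{\mathbb B})$ and, say, $y_1\not\equiv0\bmod\xi$. The locus where $y_1$ is a unit is nonempty, open and $H$-stable. After passing to a smaller polydisc we may assume that it is everything. The ratios $y_j/y_1$ are $H$-invariant, hence constant. So there is $w\in V\otimes B_{\rm dR}(C)$ with
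$$\alpha_x(v)\in B^+_{\rm dR}(C)^\times\, w\qquad\text{for all }x\in\tilde{\mathbb B}(C).$$

Choose an abstract isomorphism of $\mathbb Q_p$-algebras $B^+_{\rm dR}(C)\simeq C[[\xi]]$ lifting the identity of $C$, and write $w=\sum_j\xi^jw_j$. Let $V_{\le j}\subseteq V_C$ be the sum of the weight spaces of $\mu$ of weight at most $j$. If $x$ lies over the point of $\mathcal F$ represented by $g\in G(C)$, then
$$\alpha_x(V\otimes B^+_{\rm dR})=g\mu(\xi)(V\otimes B^+_{\rm dR}).$$
This lattice contains $w$, so $w_j\in gV_{\le j}$. This holds for a Zariski dense set of $g$, hence for all $g$.

Since $G$ is quasi-split, $V_C=\bigoplus_\lambda V_\lambda$, where $\lambda$ runs over a Galois orbit of dominant weights, and $F=\operatorname{End}_G(V)$ is a field. The intersection $\bigcap_g gV_{\le j}$ is the sum of the $V_\lambda$ with $\langle\lambda,\mu\rangle\le j$. Therefore
$$w\in\bigoplus_\lambda\xi^{\langle\lambda,\mu\rangle}V_\lambda\otimes B^+_{\rm dR}.$$
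So $\alpha_x(v)$ is a nonzero global section of the modification $\mathcal V$ of $\mathcal E(V)$ defined by this lattice. As a bundle on $X_{\rm FF}\otimes F$, this modification is the twist of $\mathcal E(V)$ by a line bundle of degree $-\sum_\lambda\langle\lambda,\mu\rangle$. The largest slope of $\mathcal V$ on $X_{\rm FF}$ is therefore $\langle\lambda,\nu-\bar\mu\rangle$. This is negative by HN-irreducibility, so $\mathcal V$ has no nonzero section. This is a contradiction. ∎

**Proposition 2.5.** *Let $C\supseteq\mathbb C_p$, let $K\subseteq\mathsf G$ be an open pro-$p$ subgroup, and let $A\subseteq[Z^1_C]$ be compact and $K$-stable. There is a $K$-equivariant homotopy $h_r:A\to[Z^1_C]$, $0\le r\le\rho$, such that $h_0$ is the inclusion and, for each $r>0$, an open subgroup fixes $h_r(A)$ pointwise. In particular, the points with open stabilizer in $\mathsf G$ are dense in $[Z_C]$.*

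*Proof.* Choose a quasicompact open subset $U\subseteq Z_C^1/K$ containing $A/K$. Let $\mathbb B_\rho$ be a small polydisc around $0$ in $\operatorname{Lie}G_C$. Consider the map
$$U\times\mathbb B_\rho\to\mathcal F_C,\qquad(x,z)\mapsto\exp(z)\cdot\pi_{\rm GM}(x),$$
where $\pi_{\rm GM}$ is the period map. Since $\pi_{\rm GM}$ is étale, for small $\rho$ this lifts to a map $U\times\mathbb B_\rho\to Z^1_C/K$ extending the inclusion of $U$.

For a test space $S\to Z^1_C$ over $U$, the pullback of $Z^1_C$ to $\mathbb B_{S,\rho}$ is a $K$-torsor with a tautological section $e$. The images of the Gauss lifts $e_r$ define a continuous $K$-equivariant homotopy $h_r$. For $r>0$ the groups $H_{s,r}$ are open by Proposition 2.4. By Proposition 2.2(2) and compactness, for fixed $r>0$ they contain a common open subgroup. The last assertion follows because $Z_C$ is a union of translates of $Z^1_C$. ∎

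### 2.3. The period domain.

**Lemma 2.6.** *Let $U$ be a partially proper open subspace of a smooth rigid space $V$ over $C$, dense after every extension of $C$. A smooth map $\mathbb B\to V$ from a closed polydisc of positive radius sends the Gauss point $\eta$ into $[U]$.*

*Proof.* Over $C'\supseteq\mathcal H(\eta)$, the preimage of $\eta$ contains an open polydisc around the tautological point. The image of this open polydisc is open in $V_{C'}$, so it meets $U_{C'}$. ∎

**Proposition 2.7.** *The space $[\mathcal F^a]$ is compactly contractible.*

*Proof.* Let $V\subseteq\mathcal F$ be an open Schubert cell, which is an affine space. Lemma 2.6 applies to $U=V\cap\mathcal F^a$. First send $x$ to the image of the Gauss point of $\mathbb B_r\subseteq\operatorname{Lie}G$ under $z\mapsto\exp(z)x$. For $r>0$ this lies in $[U]$. Next send $x\in[U]$ to the Gauss point of the polydisc in $V$ of radius $r$ centered at $x$. This homotopy stays in $[U]$, and on a compact set it is constant for large $r$. ∎

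## 3. Moving the leg.

### 3.1. A torsor over the disc.

Let $\mathcal O_E(1)$ be the Lubin–Tate line bundle on $X_{\rm FF}\otimes E$, and let $\mathbb D=\mathcal{BC}(\mathcal O_E(1))$, as a v-sheaf over $k$. By [FS21, §II.2.1] we have $\mathbb D\simeq\operatorname{Spd}k[[t]]$. The complement of the zero section is $\mathbb D^*=\operatorname{Spd}k((t))$, the diamond of the completed Lubin–Tate extension of $\breve E$. Taking the zero locus of a section gives a map $\mathbb D^*\to\mathrm{Div}^1_E$. We fix a lift $\operatorname{Spd}\mathbb C_p\to\mathbb D^*$ of the given point of $\mathrm{Div}^1_E$. This lift is a torsor under the absolute Galois group $\Gamma$ of $k((t))$. Put
$$\mathcal Z=\mathrm{Sht}_{G,b,\mu,\infty}\times_{\mathrm{Div}^1_E}\mathbb D^*,\qquad\text{so that}\qquad Z=\mathcal Z\times_{\mathbb D^*}\operatorname{Spd}\mathbb C_p .$$

Let $\mathrm{Nm}_\mu:\mathrm{Res}_{E/\mathbb Q_p}\mathbb G_m\to T$ be the norm of $\mu$. Let $\mathcal T$ be the pushout of $\mathcal O_E(1)$ along it, a $T$-torsor on $X_{\rm FF}$. Let $P=MN$ be the rational parabolic subgroup for which $M$ is the centralizer of $\bar\mu$ and $N$ has the roots $\beta$ with $\langle\beta,\bar\mu\rangle<0$.

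Let $\mathrm{Res}_{E/\mathbb Q_p}\mathbb G_m$ act on $N$ by $n\mapsto\mathrm{Nm}_\mu(a)^{-1}\,n\,\mathrm{Nm}_\mu(a)$. Over $\bar{\mathbb Q}_p$, the element $a=(a_\iota)$ acts on the root group of $\beta$ by $\prod_\iota a_\iota^{-\langle\beta,\iota\mu\rangle}$. These exponents are nonnegative and not all zero. So the action extends to the multiplicative monoid $\mathrm{Res}_{E/\mathbb Q_p}\mathbb A^1$, with $0$ acting as the trivial endomorphism. Consequently every section $\tau\in\mathbb D(S)$ defines a homomorphism of group schemes on $X_{{\rm FF},S}$,
$$c_\tau:N^{\mathcal T}\longrightarrow N,$$
where $N^{\mathcal T}$ is the twist of $N$ by $\mathcal T$.

Let $Y$ be the v-sheaf over $k$ classifying $P$-reductions $\mathcal P$ of $\mathcal E$ together with an isomorphism $\mathcal T\times^TM\simeq\mathcal P/N$. The lifts of this isomorphism to an isomorphism $\mathcal T\times^TP\simeq\mathcal P$ form an $N^{\mathcal T}$-torsor $\mathcal N$ on the curve. Let $\overline{\mathcal Z}\to Y\times\mathbb D$ classify trivializations of the $N$-torsor $c_{\tau*}\mathcal N$.

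Finally, let $\mathcal Z^{\rm cell}\subseteq\mathcal Z$ be the locus where, locally,
$$\alpha\in\mathcal E(B^+_{\rm dR})\,\mu(\xi)\,N(B^+_{\rm dR}).$$
It is the preimage of the open Schubert cell under the Hodge–Tate period map. Let $Z^{\rm cell}\subseteq Z$ be its base change.

**Proposition 3.1.** *The following statements hold.*

1. *$\overline{\mathcal Z}\to Y\times\mathbb D$ is an $N(\mathbb Q_p)$-torsor, with a canonical section $o$ over $Y\times\{0\}$.*
2. *Multiplication by $p$ on $\mathbb D$ lifts to an automorphism of $\overline{\mathcal Z}$ over $Y$. It preserves $o$ and intertwines $n$ with $\mathrm{Nm}_\mu(p)^{-1}n\,\mathrm{Nm}_\mu(p)$.*
3. *The restriction of $\overline{\mathcal Z}$ to $Y\times\mathbb D^*$ is $P(\mathbb Q_p)$-equivariantly isomorphic to $\mathcal Z^{\rm cell}$.*

*Proof.* Filter $N$ by central vector groups and use $R\Gamma(X_{{\rm FF},S},\mathcal O)=R\Gamma_{\text{proét}}(S,\mathbb Q_p)$. This shows that $N$-torsors on $X_{{\rm FF},S}$ are pro-étale locally trivial on $S$, with automorphism sheaf $\underline{N(\mathbb Q_p)}$. The section $o$ exists because $c_0$ is trivial. Claim (2) holds because $c_{p\tau}$ is $c_\tau$ followed by conjugation by $\mathrm{Nm}_\mu(p)^{-1}$.

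For (3), let $\tau\in\mathbb D^*(S)$, with leg $\infty$. Then $\mathrm{Nm}_\mu(\tau)$ is a section of $\mathcal T$ away from $\infty$. In a trivialization of $\mathcal T$ at $\infty$ it is an element $a\in\mu(\xi)T(B^+_{\rm dR})$, and $c_\tau(n)=a^{-1}na$.

A trivialization of $c_{\tau*}\mathcal N$ is thus a section $\phi$ of $\mathcal N$ away from $\infty$ which at $\infty$ has the form $\phi_0\cdot ana^{-1}$, with $\phi_0$ regular and $n\in N(B^+_{\rm dR})$. The section $\alpha=\phi(\mathrm{Nm}_\mu(\tau))$ then lies in $\mathcal P(B^+_{\rm dR})\,a\,n$. So it is a point of $\mathcal Z^{\rm cell}$.

Conversely, suppose that locally $\alpha=\alpha_0\,\mu(\xi)\,n$, with $\alpha_0$ and $n$ regular. The $P$-reduction $\alpha P$ extends across $\infty$ as $\alpha_0P$. The isomorphism of $M$-torsors sending $\mathrm{Nm}_\mu(\tau)$ to $\alpha N$ also extends, because both sections are regular sections multiplied by the central element $\mu(\xi)$. This gives a point of $Y$, and $\alpha$ determines $\phi$. The two constructions are inverse to each other. ∎

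We obtain an $N(\mathbb Q_p)$-torsor
$$q:Z^{\rm cell}\longrightarrow Y_{\mathbb C_p}=Y\times\operatorname{Spd}\mathbb C_p,$$
which is equivariant for $M(\mathbb Q_p)$. Every point of $[Z_C]$ with open stabilizer in $\mathsf G$ lies in $[Z_C^{\rm cell}]$. Indeed, its Hodge–Tate period is fixed by a Zariski dense subgroup of $G^{\rm der}$, so it lies over the generic point of the flag variety.

### 3.2. The homotopy.

The next lemma lets us pass from $\mathcal Z$ to $Z$.

**Lemma 3.2.** *Let $C\supseteq k$, and let $Q$ be an $N(\mathbb Q_p)$-torsor over the open unit disc $\mathbb D_C$. Let $\eta_r$ be the Gauss point of radius $0<r<1$ centered at $0$. Every point of $[Q]$ over $\eta_r$ has exactly one preimage in $[Q\times_{\mathbb D}\operatorname{Spd}\mathbb C_p]$.*

*Proof.* Replace $Q$ by a connected component over the closed disc of radius $r$. This is a torsor under a pro-$p$ group $H$. We must show that the decomposition group $D\subseteq\Gamma\times H$ at $\eta_r$ is everything.

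It surjects onto $H$ by Lemma 2.1. It also surjects onto $\Gamma$. Indeed, a finite separable extension of $k((t))$ has the form $k((t'))$. The preimage of the circle $|t|=r$ is a circle in the coordinate $t'$, and this has one Shilov point.

If $D$ were proper, Goursat's lemma would give nontrivial characters $\Gamma\to\mathbb Z/p$ and $H\to\mathbb Z/p$ that agree on $D$. By Artin–Schreier theory they are given by $0\ne g\in t^{-1}k[t^{-1}]$ and $f\in tC[t]$, both involving only exponents prime to $p$. Moreover
$$g-f=z^p-z\qquad\text{for some }z\in\mathcal H(\eta_r).$$
We have $|g-f|\ge|g|>1$, so $|z|<|g-f|$. The operator $\partial=t\,d/dt$ has norm at most one, and $|\partial(g-f)|=|g-f|$. Hence $|g-f|=|\partial z|\le|z|$, a contradiction. ∎

**Theorem 3.3.** *There are continuous maps $\sigma_r:[Y_{\mathbb C_p}]\to[Z]$, for $0<r<1$, with the following property. If $A\subseteq[Z^1]$ is compact and its points have open stabilizers in $\mathsf G$, then the inclusion $A\to[Z]$ is homotopic to $\sigma_r\circ q$ for all $r$ close to $1$.*

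*Proof.* For a test space $S\to Y_{\mathbb C_p}$ put
$$Q=S\times_Y\overline{\mathcal Z},\qquad\tilde Q=S\times_YZ^{\rm cell}.$$
Then $Q$ is an $N(\mathbb Q_p)$-torsor over the open unit disc $\mathbb D_S$, and $\tilde Q$ is a $\Gamma$-torsor over the restriction of $Q$ to $\mathbb D^*_S$. We measure radii using the $\mathbb C_p^\flat$-structure of $S$.

By Lemma 3.2, the Gauss lift $o_r(s)$ has a unique preimage in $[\tilde Q]$. Let $\sigma_r(s)$ be the image of this preimage under the second projection $\tilde Q\to Z$. A $\Gamma$-torsor induces a proper map of Berkovich spaces. For a proper map, any set-theoretic lift of a continuous map is continuous wherever the fiber is a single point. So $\sigma_r$ is continuous. It is compatible with base change in $S$, and hence is defined on $[Y_{\mathbb C_p}]$.

Now let $S\to Z^{\rm cell}$ be a test space with image $A$. Then $\tilde Q$ has a tautological section $\tilde e$ over a point $t_0\in\mathbb D^*(S)$, and $|t_0|$ is a constant $\rho_0$. Let $e$ be its image in $Q$. We lift the Gauss lifts $e_r$, taken on discs centered at $t_0$, to $[\tilde Q]$ as follows.

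- Let $r<\rho_0$. The disc lies in $\mathbb D^*_S$, and $t/t_0$ has roots of all orders prime to $p$ on it. So $\tilde Q$ reduces there to the product of $N(\mathbb Q_p)$ with the wild inertia subgroup of $\Gamma$. We take the Gauss lift of $\tilde e$.
- Let $r\ge\rho_0$. The disc is also centered at $0$. We take the unique preimage given by Lemma 3.2.

The resulting map $[S]\times[0,1)\to[\tilde Q]$ is continuous, by Proposition 2.2(1) for $r<\rho_0$ and by properness for $r\ge\rho_0$. Its projection to $[Z]$ depends only on $r$ and on the image of $s$ in $A$. We get a homotopy starting at the inclusion of $A$. It remains to prove that $e_r=o_r$ for $r$ close to $1$.

Let $H_{s,r}\subseteq N(\mathbb Q_p)$ be the groups attached to $o$. By Corollary 2.3 it suffices to show that $\bigcup_rH_{s,r}=N(\mathbb Q_p)$ for every $s$. By Proposition 3.1(2), this union is normalized by $\mathrm{Nm}_\mu(p)$. Conjugation by $\mathrm{Nm}_\mu(p)^{-1}$ contracts $N(\mathbb Q_p)$, so it suffices to show that the union is open.

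Fix $r\ge\rho_0$, and let $x:\operatorname{Spa}C\to Z^{\rm cell}$ be the geometric point given by $s$. Over the disc of radius $r$, the point $e(s)$ lies in the component of $o\cdot n$ for some $n\in N(\mathbb Q_p)$. Let $u\in N(\mathbb Q_p)$ fix the image of $x$ in $[Z]$. Then there are two maps $i_1,i_2:\operatorname{Spa}C'\to\operatorname{Spa}C$ with $xi_1=(xi_2)u$. The points $xi_1$ and $xi_2$ have the same image in $Y_{\mathbb C_p}$, so they are points of the same torsor over $\mathbb D_{C'}$. By base change along $i_1$ and $i_2$, both lie in the component of $o\cdot n$. Hence $o\cdot n$ and $o\cdot nu$ lie in the same component, that is, $nun^{-1}\in H_{s,r}$. Such $u$ form an open subgroup, so $H_{s,r}$ is open. ∎

A homotopy in $[Z]$ that starts in $[Z^1]$ stays in $[Z^1]$, because the target of the determinant map is totally disconnected.

**Corollary 3.4.** *For every $g\in\mathsf G$ and every compact $A\subseteq[Z^1]$, the map $A\to[Z^1]$, $x\mapsto xg$, is homotopic to the inclusion.*

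*Proof.* Let $u\in N(\mathbb Q_p)$. By Proposition 2.5 we may assume that the points of $A$ have open stabilizers. Apply Theorem 3.3 to $A\cup Au$. Since $q(xu)=q(x)$, the claim holds for $u$.

The elements for which the claim holds for all $A$ form a normal subgroup of $\mathsf G$. By HN-irreducibility, $\mu$ is noncentral in every $\mathbb Q_p$-simple factor of $G^{\rm der}$, so $N$ meets every factor nontrivially. These factors are quasi-split and simply connected, so their groups of rational points have no proper noncentral normal subgroups [Tit64]. Hence the normal subgroup is all of $\mathsf G$. ∎

### 3.3. The first main theorem.

**Theorem 3.5.** *Let $\Lambda$ be a field whose characteristic does not divide the pro-order of any compact subgroup of $\mathsf G$. For every compact open $K\subseteq\mathsf G$, the space $[Z^1]/K$ has the $\Lambda$-cohomology of a point.*

*Proof.* Write $X=[Z^1]$ and $V^i=\varinjlim_KH^i(X/K,\Lambda)$. This is a smooth representation of $\mathsf G$, and transfer gives $(V^i)^K=H^i(X/K,\Lambda)$.

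A class $c\in H^i(X/K,\Lambda)$ vanishes if its pullback to every compact $K$-stable subset $A\subseteq X$ vanishes. Indeed, $H^i(A)=\varinjlim_{K'}H^i(A/K')$, with injective transition maps. So $c$ vanishes on every compact subset of $X/K$, and hence on every singular cycle. Corollary 3.4 now shows that $\mathsf G$ acts trivially on $V^i$. Therefore every transition map $X/K'\to X/K$ is an isomorphism on cohomology.

Let $\mathcal B$ be the Bruhat–Tits building of $\mathsf G$, and put $W=X\times^{\mathsf G}\mathcal B$. Since $Z^1\to\mathcal F^a$ is a torsor, $\mathsf G$ acts properly on $X$ with quotient $[\mathcal F^a]$. The building is the universal proper $\mathsf G$-space [BCH94], so there is an equivariant map $X\to\mathcal B$. Contracting along geodesics to its graph shows that $W\to[\mathcal F^a]$ is a homotopy equivalence. By Proposition 2.7, $W$ is acyclic.

On the other hand, let $\mathfrak a$ be a closed alcove, with Iwahori subgroup $I$. It is a strict fundamental domain for $\mathsf G$. So $W$ is built by attaching a piece $(X/K_F)\times\bar F$ for each face $F$ of $\mathfrak a$, where $K_F\supseteq I$ is the stabilizer of $F$. Each map $X/I\to X/K_F$ is an isomorphism on cohomology. By induction on the skeleta of $\mathfrak a$, so is the natural map $(X/I)\times\mathfrak a\to W$. Thus $X/I$ is $\Lambda$-acyclic, and so is every $X/K$. ∎

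## 4. Contractibility for $\mathrm{GL}_n$ and $\mathrm{GSp}_{2g}$.

### 4.1. Contracting Banach–Colmez spaces in families.

**Lemma 4.1.** *Let $U$ be a small v-sheaf over $\mathbb C_p$, and let*
$$0\to\mathcal O^l\to\mathcal W\to\mathcal K\to0$$
*be an exact sequence of vector bundles on $X_{{\rm FF},U}$. Assume that $\mathcal K$ has constant rank, constant degree $m$, and all slopes in $(0,1)$. Assume also that $\mathcal W$ is a subbundle of a bundle $\mathcal V$ defined over $\mathbb C_p$.*

*Let $\Omega\subseteq[\mathcal{BC}(\mathcal W)]$ be an open subset which, over every geometric point $y$ of $U$, is the preimage of a dense subset of $[\mathcal{BC}(\mathcal K_y)]$. Let $A\subseteq\Omega$ be the image of a test space over which $\mathcal W$ has positive slopes. Then there is a continuous map $\zeta:[U]\to\Omega$ such that the inclusion $A\to\Omega$ is homotopic to $A\to[U]\xrightarrow{\zeta}\Omega$.*

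*Proof.* Let $\mathbb B$ be a unit polydisc in the affine space of linear maps $\phi:\mathcal V|_\infty\to\mathbb A^m$. For any $X$ over $\mathbb C_p$, the Gauss point defines a continuous section $\gamma:[X]\to[X\times\mathbb B]$, natural in $X$.

Let $U'\subseteq U\times\mathbb B$ be the open locus where $\phi$ is surjective on $\mathcal W|_\infty$ and the kernel $\mathcal W_0$ of $\mathcal W\to\mathcal O_\infty^m$ is semistable of slope $0$. In a geometric fiber over $U$, the surjective $\phi$ form a dense Zariski open set, which maps smoothly to a Grassmannian. The set $U'$ is the preimage of the admissible locus for $\mathcal W$. This locus is dense by [GL22], since the slopes of $\mathcal W$ lie in $[0,1]$. So $\gamma([U])\subseteq[U']$ by Lemma 2.6.

Over $U'$, the map $\phi:\mathcal{BC}(\mathcal W)\to\mathbb A^m$ is a torsor under the local system $\mathbb L=\mathcal{BC}(\mathcal W_0)$, which is constant on test spaces. For $x\in[\mathcal{BC}(\mathcal W)]$, take the Gauss lift of $\gamma(x)$ on the polydisc of radius $r$ centered at its image in $\mathbb A^m$. Let $\Phi_r(x)$ be the projection of this lift to $[\mathcal{BC}(\mathcal W)]$. This is continuous in $(x,r)$, and $\Phi_0$ is the identity.

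We claim that $\Phi_r(x)\in\Omega$ for every $x$ and every $r>0$. We work over a geometric point. Let $\mathbb V_r$ be the component of $0$ over the polydisc of radius $r$, with stabilizer $\mathbb L_r\subseteq\mathbb L$. Since $p\mathbb L_r=\mathbb L_{|p|r}$, the union $\mathbb L^0=\bigcup_r\mathbb L_r$ is a subspace in which each $\mathbb L_r$ is open. The union $\mathbb V^0=\bigcup_r\mathbb V_r$ is a connected reduction of the torsor to $\mathbb L^0$. It is therefore the identity component of $\mathcal{BC}(\mathcal W)$.

Write $\mathcal W=\mathcal W^{>0}\oplus\mathcal O^a$, so that $\mathbb V^0=\mathcal{BC}(\mathcal W^{>0})$. As $\operatorname{Hom}(\mathcal K,\mathcal O)=0$, the map $\mathcal W^{>0}\to\mathcal K$ is surjective with kernel $\mathcal O^{l-a}$. So $\mathbb V^0\to\mathcal{BC}(\mathcal K)$ is a $\mathbb Q_p^{l-a}$-torsor, and in particular it is open. After a field extension as in Lemma 2.6, the preimage of $\Phi_r(x)$ contains the part of $x+\mathbb V_r$ lying over some open polydisc. This part is open in $x+\mathbb V^0$. Its image in $\mathcal{BC}(\mathcal K)$ is thus open, so it meets the given dense subset. This proves the claim.

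Let $\zeta_r:[U]\to\Omega$ be the zero section followed by $\Phi_r$. Over $A$ we have $a=0$, and hence $\mathbb L^0=\mathbb L$. By Corollary 2.3, for large $r$ the restriction of $\Phi_r$ to $A$ is the projection to $[U]$ followed by $\zeta_r$. ∎

### 4.2. The space at infinite level.

From now on we are in one of two cases.

- *Linear case.* $G=\mathrm{GL}_n$ and $\mu=(1^d,0^c)$ with $c,d\ge1$.
- *Symplectic case.* $G=\mathrm{GSp}_{2g}$ and $\mu=(1^g,0^g)$. We put $c=d=g$.

Apart from the trivial case of $\mathrm{GL}_1$, every HN-irreducible datum for these groups is a central twist of one of these, and twisting does not change $Z$. We view $\mathcal E$ as a vector bundle. HN-irreducibility says that its slopes lie in $(0,1)$.

The space $Y$ classifies *frames*, that is, exact sequences
$$0\to\mathcal O^c\xrightarrow{\,v\,}\mathcal E\xrightarrow{\,f\,}\mathcal O(1)^d\to0 .$$
In the symplectic case a frame includes an identification of the similitude bundle with $\mathcal O(1)$, the subbundle $v$ is Lagrangian, and $f$ is dual to $v$. The extension class of a frame is a $c\times d$ matrix $\epsilon$ with entries in $H^1(X_{\rm FF},\mathcal O(-1))$. It is symmetric in the symplectic case. We call a geometric point of $Y$ *generic* if the entries of $\epsilon$ satisfy no $\mathbb Q_p$-linear relation other than this symmetry.

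We use the following observation repeatedly. An extension of $\mathcal O(1)^{a'}$ by $\mathcal O^a$ has slopes in $[0,1]$. It has slope $0$ exactly when a nonzero map $\mathcal O^a\to\mathcal O$ extends to it, that is, when the rows of its matrix are linearly dependent over $\mathbb Q_p$. Dually, it has slope $1$ exactly when the columns are dependent.

**Lemma 4.2.** *If $x\in[Z_C]$ has open stabilizer in $\mathsf G$, then $q(x)$ is generic. In particular, generic points are dense in $[Y_C]$.*

*Proof.* View $\epsilon$ as an element of $\operatorname{Lie}N\otimes H^1(X_{\rm FF},\mathcal O(-1))$. Let $\mathfrak n'\subseteq\operatorname{Lie}N$ be the smallest $\mathbb Q_p$-subspace such that $\epsilon\in\mathfrak n'\otimes H^1(X_{\rm FF},\mathcal O(-1))$. It is unchanged by field extension, so it is stable under an open subgroup of $M(\mathbb Q_p)\cap\mathsf G$. Such a subgroup acts irreducibly on $\operatorname{Lie}N$. Also $\mathfrak n'\ne0$, because $\mathcal E$ does not have slope $0$. So $\mathfrak n'=\operatorname{Lie}N$. Density follows from Proposition 2.5 and the surjectivity of $q$. ∎

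**Lemma 4.3.** *Let $\mathcal K$ be a vector bundle on $X_{{\rm FF},C}$ with slopes in $(0,1)$.*

1. *Every nonzero section $w$ of $\mathcal K$ is nowhere vanishing.*
2. *If $\operatorname{rk}\mathcal K-\deg\mathcal K\ge2$, then the $w\neq0$ for which $\mathcal K/w$ has slopes in $(0,1)$ are dense in $[\mathcal{BC}(\mathcal K)]$.*
3. *If $\mathcal K$ has rank at least $4$ and a symplectic form with values in $\mathcal O(1)$, the same holds for $w^\perp/w$.*

*Proof.* Claim (1) holds because $\mathcal K$ has no line subbundle of positive degree.

In (2) and (3), $\mathcal K$ is the bundle of an HN-irreducible datum. Let $Y'$ be its space of frames. We show that every nonzero $w$ is the first vector $v_1$ of a frame. The slopes of $\mathcal K/w$ are positive. They are at most $1$, because the preimage in $\mathcal K$ of a subbundle of slope greater than $1$ would have slope at least $1$. In case (3), self-duality then shows that $w^\perp/w$ has slopes in $[0,1]$.

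A bundle with slopes in $[0,1]$ is the sum of copies of $\mathcal O$, copies of $\mathcal O(1)$, and a bundle with slopes in $(0,1)$. In the symplectic case the splitting can be chosen compatibly with the form. The last summand has a frame by Proposition 2.5 and Lemma 4.2. So $\mathcal K/w$, respectively $w^\perp/w$, has a frame. Since $H^1(X_{{\rm FF},C},\mathcal O)=0$, it lifts to a frame of $\mathcal K$ starting with $w$.

Thus $v_1:[Y'_C]\to[\mathcal{BC}(\mathcal K)]\setminus\{0\}$ is continuous and surjective. By Lemma 4.2 the image of the generic points is dense. For a generic frame, $\mathcal K/v_1$, respectively $v_1^\perp/v_1$, is the extension given by a nonempty submatrix of $\epsilon$. So its slopes lie in $(0,1)$. ∎

**Proposition 4.4.** *The space $[Z^1]$ is compactly contractible.*

*Proof.* On $Z^1$ the determinant, respectively the similitude, of $\alpha$ is fixed. So $q$ maps $Z^1\cap Z^{\rm cell}$ to the subspace $Y^1\subseteq Y_{\mathbb C_p}$ of frames inducing a fixed isomorphism $\delta:\det\mathcal E\simeq\mathcal O(d)$, respectively a fixed identification of the similitude bundle. By Proposition 2.5 and Theorem 3.3, it suffices to show that $q:A\to[Y^1]$ is null-homotopic when $A$ is compact and its points have open stabilizers.

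We construct a tower
$$Y^1=Y_e\to\dots\to Y_0=\operatorname{Spd}\mathbb C_p ,$$
and, for $j<e$, an exact sequence $0\to\mathcal O^l\to\mathcal W_j\to\mathcal K_j\to0$ over $Y_j$. In each case $\mathcal W_j$ is a subbundle of $\mathcal E\oplus\mathcal E^\vee(1)$, and $Y_{j+1}\subseteq\mathcal{BC}(\mathcal W_j)$ is the locus of sections whose image in $\mathcal K_j$ vanishes nowhere.

In the symplectic case, let $e=g$ and let $Y_j$ classify isotropic subbundles $v:\mathcal O^j\to\mathcal E$. Put $\mathcal W_j=v^\perp$ and $\mathcal K_j=v^\perp/v$.

In the linear case, let $e=n-1$. For $j\le n-2$ put $a=\min(j,c-1)$, and let $Y_j$ classify complexes
$$\mathcal O^{a}\xrightarrow{\,v\,}\mathcal E\xrightarrow{\,f\,}\mathcal O(1)^{j-a}$$
with $v$ a subbundle and $f$ surjective. Let $\mathcal H=\ker f/\operatorname{im}v$. There are three kinds of steps.

- For $j<c-1$ we add a vector $v_{j+1}$. Here $\mathcal W_j=\mathcal E$ and $\mathcal K_j=\mathcal H$.
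- For $c-1\le j<n-2$ we add a component of $f$. Here $\mathcal W_j=(\operatorname{coker}v)^\vee(1)$ and $\mathcal K_j=\mathcal H^\vee(1)$.
- For $j=n-2$ we add the pair $(v_c,f_d)$. Now $\mathcal H$ has rank two, and $\delta$ gives an isomorphism $\mathcal H\simeq\mathcal H^\vee(1)$. With a suitable sign, the pair completes a frame of determinant $\delta$ exactly when $v_c$ vanishes nowhere in $\mathcal H$ and corresponds to $f_d$ under this isomorphism. So we take $\mathcal K_j=\mathcal H$ and
$$\mathcal W_j=\ker f\times_{\mathcal H}(\operatorname{coker}v)^\vee(1).$$

For $j<e$, let $U_j\subseteq Y_j$ be the open locus where $\mathcal K_j$ has slopes in $(0,1)$. Put $U_e=Y_e$, and note that $U_0=Y_0$. Let $A_j$ be the image of $A$ in $[Y_j]$.

The frames in $q(A)$ are generic by Lemma 4.2. At such a frame, $\mathcal K_j$ is the extension given by a nonempty submatrix of $\epsilon$ or of its transpose. Hence $A_j\subseteq[U_j]$.

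The same description shows that $\mathcal W_j$ has positive slopes over $A_j$, except that the last linear step needs a separate argument. There $\mathcal W_j$ is an extension of $\mathcal O(1)$ by the bundle $\mathcal O^{n-1}$ spanned by $v_1,\dots,v_{c-1}$, $f_1,\dots,f_{d-1}$ and $(v_c,f_d)$. Under the two projections its class maps, up to scalars, to the last column and the last row of $\epsilon$. These contain $n-1$ independent entries. So the $n-1$ components of the class are independent, and $\mathcal W_j$ has positive slopes.

By Lemma 4.3, we may apply Lemma 4.1 with $U=U_j$ and $\Omega=[U_{j+1}\times_{Y_j}U_j]$. It shows that $A_{j+1}\to[U_{j+1}]$ factors, up to homotopy, through $A_j\to[U_j]$. Since $[U_0]$ is a point, $A_e\to[Y^1]$ is null-homotopic by induction. ∎

### 4.3. The second main theorem.

Transfer does not control the $\mathbb F_p$-cohomology of a quotient by a pro-$p$ group. We use the following substitute. As in Quillen's treatment of equivariant cohomology [Qui71], the proof uses a spectral sequence over the orbit space.

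**Lemma 4.5.** *Let a uniform pro-$p$ group $K$ act continuously on a locally compact, $\sigma$-compact Hausdorff space $X$, with $X/K$ finite dimensional. Assume that $X$ is compactly contractible. Assume also that every compact $K$-stable subset can be moved by a $K$-equivariant homotopy into the fixed locus of an open subgroup. Then $H^a(X/K,\mathbb F_p)=0$ for $a>0$.*

*Proof.* All coefficients are $\mathbb F_p$. Let $K_n$ be a decreasing basis of open normal subgroups, and put $X_n=X^{K_n}$. Let $A_n$ be a cofinal sequence of compact $K$-stable subsets of $X$. Equivariant homotopies preserve each $X_n$. So the inclusions $A_n\cap X_n\subseteq A_n$ form an isomorphism of ind-systems up to equivariant homotopy. It follows that
$$R\varprojlim_nR\Gamma(X_n)=\mathbb F_p,\qquad R\varprojlim_nR\Gamma(X_n/K)=R\Gamma(X/K).\tag{4.1}$$

Let $\pi:X\to X/K$ be the projection and let $D=\dim K$. By [Laz65], $\mathbb F_p$ has a resolution $F_\bullet$ of length $D$ by finite free $\mathbb F_p[[K]]$-modules, and $H^D(K,-)$ is the functor of coinvariants. Consider the complex of sheaves
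$$\mathcal C=\operatorname{Hom}_{\mathbb F_p[[K]]}(F_\bullet,\pi_*\mathbb F_p)$$
on $X/K$. Its terms are finite sums of copies of $\pi_*\mathbb F_p$. By (4.1), the complex $R\varprojlim_nR\Gamma(X_n/K,\mathcal C)$ is concentrated in degrees at most $D$.

For each conjugacy class of open subgroups $H\subseteq K$, let $j_H$ be the inclusion of the locally closed stratum of $X/K$ where the stabilizer is conjugate to $H$. Each $X_n/K$ is a finite union of strata. On the stratum of $H$, every cohomology sheaf $\mathcal H^b(\mathcal C)$ is a local system with monodromy in the finite $p$-group $N_K(H)/H$. It is therefore an iterated extension of constant sheaves.

Next we claim that
$$\mathcal H^D(\mathcal C)|_{X_n/K}\simeq\bigoplus_{H\supseteq K_n}j_{H!}\mathbb F_p ,\tag{4.2}$$
the sum being over conjugacy classes. The left side is $(\pi_*\mathbb F_p)_K$. Summing a function over an orbit identifies each of its stalks with $\mathbb F_p$. Take a locally constant function near an orbit with stabilizer $H$. On a nearby orbit with stabilizer $H'\subseteq H$, its sum is $[H:H']$ times its sum over the first orbit. So the sum is locally constant along each stratum and vanishes near the boundary of that stratum. It therefore defines a map to the right side of (4.2), which is bijective on stalks.

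Let $i$ be the largest integer such that $H^i(X/K,j_{H!}\mathbb F_p)\ne0$ for some open $H$. The degrees that occur are bounded because $X/K$ is finite dimensional. We have $H^a(X_n/K,\mathcal H^b(\mathcal C))=0$ for $a>i$. The hypercohomology spectral sequence and (4.2) then give
$$H^{i+D}(X_n/K,\mathcal C)=\bigoplus_{H\supseteq K_n}H^i(X/K,j_{H!}\mathbb F_p).$$
The transition maps are the projections, so the inverse limit is nonzero. This forces $i+D\le D$, that is, $i=0$.

Hence $H^a(X_n/K)=0$ for $a>0$, and the transition maps on $H^0$ are surjective. We conclude by (4.1). ∎

**Theorem 4.6.** *In the linear and symplectic cases, $[Z^1]/K$ is contractible for every compact open subgroup $K\subseteq\mathsf G$.*

*Proof.* Write $X=[Z^1]$. Suppose first that $K$ is uniform. By Propositions 2.5 and 4.4 and Lemma 4.5, $X/K$ is $\mathbb F_p$-acyclic. Now take coefficients in $\mathbb Q$, or in $\mathbb F_\ell$ with $\ell\ne p$. As in the proof of Theorem 3.5, cohomology classes are detected on compact subsets of $X$. So $X/K$ is acyclic for these coefficients too, by Proposition 4.4. Hence it is $\mathbb Z$-acyclic.

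A general $K$ has a uniform open normal subgroup. The quotient of a finite dimensional paracompact $\mathbb Z$-acyclic space by a finite group is $\mathbb Z$-acyclic [Bre72, Chapter III, §7]. So $X/K$ is $\mathbb Z$-acyclic for every $K$.

It remains to show that $\Pi=\pi_1(X/K)$ is trivial. Let $\tilde X\to X/K$ be the universal cover. The space $X$ is simply connected, so path lifting defines a lift $\psi:X\to\tilde X$ of the projection. Lifting null-homotopies shows that $\psi$ is continuous on compact subsets, and hence continuous.

There is a continuous homomorphism $\chi:K\to\Pi$ with $\psi(x\kappa)=\psi(x)\chi(\kappa)$ for $\kappa\in K$. It is surjective, since $\psi$ induces a section of the connected cover $\tilde X/\chi(K)\to X/K$. Let $K'$ be its kernel, which is open. Then $\Pi=K/K'$ is finite. It acts freely on $X/K'$, because $X/K'$ maps equivariantly to $\tilde X$. By Smith theory, a nontrivial finite group cannot act freely on a finite dimensional $\mathbb Z$-acyclic space. So $\Pi$ is trivial.

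Thus $X/K$ is simply connected and acyclic. It has the homotopy type of a CW complex, so it is contractible. ∎

## References.

[BCH94] P. Baum, A. Connes, N. Higson, *Classifying space for proper actions and K-theory of group C\*-algebras*, Contemp. Math. 167 (1994).

[Ber90] V. Berkovich, *Spectral theory and analytic geometry over non-Archimedean fields*, AMS, 1990.

[Ber95] V. Berkovich, *The automorphism group of the Drinfeld half-plane*, C. R. Acad. Sci. Paris 321 (1995).

[Ber99] V. Berkovich, *Smooth p-adic analytic spaces are locally contractible*, Invent. Math. 137 (1999).

[BGR84] S. Bosch, U. Güntzer, R. Remmert, *Non-Archimedean analysis*, Springer, 1984.

[Bre72] G. Bredon, *Introduction to compact transformation groups*, Academic Press, 1972.

[Che14] M. Chen, *Composantes connexes géométriques de la tour des espaces de modules de groupes p-divisibles*, Ann. Sci. ÉNS 47 (2014).

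[dJ95] A. J. de Jong, *Étale fundamental groups of non-Archimedean analytic spaces*, Compositio Math. 97 (1995).

[Far07] L. Fargues, *Application de Hodge–Tate duale d'un groupe de Lubin–Tate, immeuble de Bruhat–Tits du groupe linéaire et filtrations de ramification*, Duke Math. J. 140 (2007).

[FS21] L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.

[GL22] I. Gleason, J. Lourenço, *On the connectedness of p-adic period domains*, arXiv:2210.08625.

[Gle21] I. Gleason, *On the geometric connected components of moduli spaces of p-adic shtukas and local Shimura varieties*, arXiv preprint, 2021.

[GLX26] I. Gleason, D. G. Lim, Y. Xu, *The connected components of affine Deligne–Lusztig varieties*, arXiv:2208.07195.

[Laz65] M. Lazard, *Groupes analytiques p-adiques*, Publ. Math. IHÉS 26 (1965).

[PR24] G. Pappas, M. Rapoport, *p-adic shtukas and the theory of global and local Shimura varieties*, Camb. J. Math. 12 (2024).

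[Qui71] D. Quillen, *The spectrum of an equivariant cohomology ring I*, Ann. of Math. 94 (1971).

[Ray90] M. Raynaud, *p-groupes et réduction semi-stable des courbes*, The Grothendieck Festschrift III, Birkhäuser, 1990.

[RV14] M. Rapoport, E. Viehmann, *Towards a theory of local Shimura varieties*, Münster J. Math. 7 (2014).

[RZ96] M. Rapoport, T. Zink, *Period spaces for p-divisible groups*, Ann. of Math. Studies 141, 1996.

[Sch13] P. Scholze, *p-adic Hodge theory for rigid-analytic varieties*, Forum Math. Pi 1 (2013).

[Sch17] P. Scholze, *Étale cohomology of diamonds*, arXiv:1709.07343.

[Str08] M. Strauch, *Geometrically connected components of Lubin–Tate deformation spaces with level structures*, Pure Appl. Math. Q. 4 (2008).

[SW20] P. Scholze, J. Weinstein, *Berkeley lectures on p-adic geometry*, Ann. of Math. Studies 207, 2020.

[SZ25] X. Shen, R. Zhao, *Bruhat–Tits buildings and p-adic period domains*, arXiv:2502.13468.

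[Tit64] J. Tits, *Algebraic and abstract simple groups*, Ann. of Math. 80 (1964).

[Wei16] J. Weinstein, *Semistable models for modular curves of arbitrary level*, Invent. Math. 205 (2016).
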